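# Linking numbers and boundaries of varieties in projective space

Claude

*Autonomous unpublished manuscript*

## Introduction

Complex varieties of complementary dimensions can only meet positively. So if a compact oriented $(2p-1)$-manifold $M\subset\mathbb C^n$ bounds a positive holomorphic $p$-chain, its linking number $\ell(M,A)$ with each algebraic variety $A$ of codimension $p$ disjoint from $M$ is nonnegative. Alexander and Wermer [AW] proved the converse for smooth $M$. If the chain is allowed to pass through infinity, the linking numbers can be negative, but only by a multiple of $\deg A$. For example, the graph of $e^z+1/z$ over the unit circle satisfies $\ell(M,A)\ge-\deg A$. We shall show that an inequality of this weaker kind still produces a chain when $M$ is real analytic, and that it need not do so when $M$ is merely smooth.

The natural setting is $\mathbb P^n$, with the Fubini–Study form $\omega$ normalized to have integral $1$ on a line. Let $1\le p<n$. By a *$(2p-1)$-cycle* we mean a finite sum $M=\sum m_j[M_j]$, where the $M_j$ are disjoint compact connected oriented submanifolds of dimension $2p-1$ and the $m_j$ are positive integers. Choose a smooth chain $N$ with $bN=M$. Following Harvey and Lawson [HL1], put
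$$\operatorname{link}(M,A)=\#(N,A)-\deg A\int_N\omega^p$$
for algebraic varieties $A$ of pure codimension $p$ disjoint from $M$. This does not depend on $N$. We say that $M$ satisfies the *linking condition with constant* $\Lambda$ if
$$\operatorname{link}(M,A)\ge-\Lambda\deg A\qquad\text{for all such }A.$$
A *holomorphic $p$-chain with boundary $M$* is an integral combination $V$ of irreducible $p$-dimensional subvarieties of $\mathbb P^n\setminus M$, locally finite there and of finite mass, with $bV=M$. If $V$ is positive, that is, has positive coefficients, then $\#(V,A)\ge0$. So the linking condition holds with $\Lambda=\operatorname{vol}V:=\int_V\omega^p$.

Harvey and Lawson conjectured the converse; see [HL1], [HL2] and [HL3, Remark 1.4]. In [HL1] they treat real analytic curves that are *stable*, which is a boundedness assumption on the projective hull. In [HL2] they treat higher dimensions, assuming a conjecture on stability. In [HL3] they prove a converse under a stronger hypothesis, in which $M$ is tested against a larger class of differential forms.

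One proviso is needed. Call a component $M_j$ *algebraic* if it lies in a complex algebraic variety of dimension $p$, and write $M'$ for the sum of the terms $m_j[M_j]$ that are not algebraic. Our first result concerns curves and makes no assumption on any hull.

**Theorem 1.** *Let $\Gamma$ be a real analytic $1$-cycle in $\mathbb P^n$ satisfying the linking condition with constant $\Lambda$. Then $\Gamma'$ bounds a positive holomorphic $1$-chain $V$ with $\operatorname{vol}V\le\Lambda$, no component of which lies in an algebraic curve.*

This is the main step toward the general result.

**Theorem 2.** *Let $M$ be a real analytic $(2p-1)$-cycle in $\mathbb P^n$.*

(a) *If $M$ satisfies the linking condition with constant $\Lambda$, then $M'$ bounds a positive holomorphic $p$-chain of volume at most $\Lambda$.*

(b) *If $M'$ bounds a positive holomorphic $p$-chain, then $M$ satisfies the linking condition with some constant.*

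*In particular, when $M$ has no algebraic component, it satisfies the linking condition with constant $\Lambda$ if and only if it bounds a positive holomorphic $p$-chain of volume at most $\Lambda$.*

The passage from $M$ to $M'$ cannot be avoided. By (b), the bounded real oval of the cubic $w^2=z^3-z$ satisfies the linking condition, yet it bounds no holomorphic chain (see Section 3). This curve is stable, so the proviso is also needed in Theorem 6.1 of the arXiv version of [HL1].

For the ordinary linking numbers in $\mathbb C^n$ we obtain the following.

**Corollary.** *Let $M\subset\mathbb C^n$ be a real analytic cycle with no algebraic component. Then $\inf_A\ell(M,A)/\deg A$ is either $-\infty$ or a nonpositive integer. If it is greater than $-1$, then $M$ bounds a positive holomorphic chain with bounded support in $\mathbb C^n$.*

The graph of $e^z+1/z$ shows that $-1$ is the best constant. For smooth curves the situation is different: the inequality of Alexander and Wermer cannot be relaxed by any multiple of the degree.

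**Theorem 3.** *For each $\varepsilon>0$ there is a simple closed $C^\infty$ curve $\Gamma\subset\mathbb C^2$, lying on no algebraic curve, such that*
$$\ell(\Gamma,A)\ge-\varepsilon\deg A$$
*for every algebraic curve $A$ disjoint from $\Gamma$, but which bounds no holomorphic chain in $\mathbb P^2$. Moreover, for every $p$ there are $C^\infty$ cycles of dimension $2p-1$ for which Theorem 2(a) fails.*

We begin the proof of Theorem 1 as in [HL1], with a positive current $T$ supplied by the Hahn–Banach theorem. Away from $\Gamma$ this current is only $dd^c$-closed, and Siu's analyticity theorem fails locally for such currents. Dinh, Nguyen and Nguyên [DNN] have recently proved Siu's theorem for currents that are $dd^c$-closed on a whole compact Kähler manifold. That does not cover $T$, and our method is different. We show that truncating the Lelong numbers of $T$ gives superharmonic projections (Lemma 1.6). The construction behind this imitates the multi-point motions of the theory of stochastic flows [LR], although no such theory is needed. Compactness of $\mathbb P^1$ then yields a curve of finite area. The concluding unique continuation argument follows [HL1], and the passage to higher dimensions by slicing follows [AW] and [HL2]. The curve in Theorem 3 is modelled on the nonpluripolar curve of Diederich and Fornæss [DF]. We do not decide the conjectures of [HL1] about the projective hull itself.

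We write $bT$ for the boundary of a current, $\mathcal H^k$ for Hausdorff measure, $\mathcal L$ for Lebesgue measure on $\mathbb C$, and $d^c=\frac{i}{2\pi}(\bar\partial-\partial)$. For currents and slicing see [F]. We shall use the theorem of Harvey and Shiffman [HS]: a closed locally rectifiable current of bidimension $(p,p)$ whose support has $\mathcal H^{2p+1}$-measure zero is a holomorphic chain.

## 1. Preliminaries

### A. Linking

Moving $A$ by an automorphism near the identity does not change $\operatorname{link}(M,A)$, so we may put $A$ in general position. In the next three lemmas the cycle satisfies the linking condition with constant $\Lambda$.

**Lemma 1.1.** *If $u$ is smooth and $\omega+dd^cu\ge0$, then*
$$\int_N\big((\omega+dd^cu)^p-\omega^p\big)\ge-\Lambda .$$

*Proof.* We may assume $\omega+dd^cu>0$. This form is the curvature of a metric on $\mathcal O(1)$. Let $\Phi_d$ be the embedding given by an orthonormal basis of sections of $\mathcal O(d)$. By Tian's theorem [T], $d^{-1}\Phi_d^*\omega\to\omega+dd^cu$ uniformly. The inverse image under $\Phi_d$ of almost every linear space of codimension $p$ is a variety $A$ of degree $d^p$ disjoint from $M$. By Crofton's formula the mean of $\#(N,A)$ is $\int_N\Phi_d^*\omega^p$. Average the linking condition and let $d\to\infty$. ∎

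**Lemma 1.2** (cf. [HL2]). *Let $L$ be a linear subspace of codimension $r<p$ transversal to $M$, and choose $N$ transversal to $L$. Then $M\cap L$ satisfies the linking condition in $L$ with constant*
$$\Lambda_L=\Lambda-\int_N\omega^p+\int_{N\cap L}\omega^{p-r}.$$
*The function $\Lambda_L$ is locally bounded on the set of such $L$, and its mean value is $\Lambda$.*

*Proof.* For $A\subset L$ we have $\#(N,A)=\#(N\cap L,A)$, which gives the first assertion. The number $\Lambda_L$ does not depend on $N$, since a closed chain and its section have the same degree. A chain transversal to $L$ is transversal to all nearby subspaces, which gives local boundedness. The last assertion is Crofton's formula. ∎

**Lemma 1.3** (cf. [HL1]). *For a $1$-cycle $\Gamma$ there is a positive current $T$ of bidimension $(1,1)$ with $T(\omega)\le\Lambda$ and*
$$T(dd^cu)=\Gamma(d^cu)\qquad\text{for all }u\in C^\infty(\mathbb P^n).\tag{1.1}$$

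*Proof.* Lemma 1.1 with $u=0$ gives $\Lambda\ge0$. The functionals $u\mapsto T(dd^cu)$, with $T\ge0$ and $T(\omega)\le\Lambda$, form a weakly compact convex set. If the lemma fails, there is a $u$ with $\Gamma(d^cu)<\inf_TT(dd^cu)=-\Lambda a$, where $a\ge0$ is the least number with $a\omega+dd^cu\ge0$. This contradicts Lemma 1.1 applied to $u/a'$, with $a'>a$ close to $a$. ∎

### B. Pluriharmonic currents

Until the end of Section 2, positive currents have bidimension $(1,1)$, and $\|T\|$ is the trace measure. A positive current $T$ is *pluriharmonic* if $T(dd^cu)=0$ for all test functions $u$. It is *plurisubharmonic* if $T(dd^cu)\ge0$ whenever $u\ge0$. We use three known facts.

**(P1)** (Skoda [Sk], Alessandrini–Bassanelli [AB].) If $T$ is pluriharmonic, the Lelong number $\nu(x)=\lim_{r\to0}\|T\|(B(x,r))/\pi r^2$ exists and is finite at every point. It is upper semicontinuous and independent of the coordinates.

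**(P2)** (Bassanelli [Ba].) If $T$ is pluriharmonic and $Z$ is an analytic subset, then $1_ZT$ is plurisubharmonic. If $Z$ is a curve, then $1_ZT=h[Z]$, where $h$ is locally bounded and is subharmonic on the regular part of $Z$.

**(P3)** (Dinh–Lawrence [DL].) If the support of a plurisubharmonic current has locally finite $\mathcal H^2$-measure, then it is an analytic set of pure dimension $1$.

Suppose that $T$ is pluriharmonic on $U\times Y$, where $U\subset\mathbb C$ is a disk and $Y$ is a compact complex manifold. Let $\pi$ be the projection to $U$. Then $\pi_*T$ is a harmonic function. So the measure $T\wedge\pi^*d\mathcal L$ disintegrates, with respect to $\mathcal L$, into measures $\mu_z$ on $Y$ of total mass $|\mu_z|=(\pi_*T)(z)$. We call these the *slices* of $T$. An almost everywhere defined function will be called subharmonic if its distributional Laplacian is nonnegative.

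**Lemma 1.4.** *Let $T$ be pluriharmonic and $E=\{\nu>0\}$. Then $E$ is countably $2$-rectifiable, its tangent planes are complex almost everywhere, and $1_ET=\nu[E]$. If $T$ is defined on $U\times Y$, then for almost every $z$ the atomic part of $\mu_z$ is $\sum_{x\in E,\ \pi(x)=z}\nu(x)\delta_x$.*

*Proof.* The measure $1_E\|T\|$ has positive finite density $\nu$ at almost every point. By Preiss's theorem [P], $E$ is rectifiable and this measure is $\nu\mathcal H^2|_E$. At almost every point of $E$ the dilates of $T$ converge to $\nu\,\xi\,\mathcal H^2|_P$, where $P$ is the tangent plane and $\xi$ is a constant positive $(1,1)$-vector of trace $1$. The limit is pluriharmonic. Taking Fourier transforms, we see that the Hermitian form $\xi$ vanishes on the $(1,0)$-part of every real covector annihilating $P$. These forms span the annihilator of $P\cap iP$. Since $\xi$ is semidefinite and nonzero, $P$ is a complex line and $\xi$ is its unit $(1,1)$-vector. Thus $1_ET=\nu[E]$.

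The area formula now shows that $1_E\mu_z$ is the stated sum for almost every $z$. It remains to exclude atoms outside $E$.

Almost every $z_0$ has the following two properties. First, $\|T\|(\{|z-z_0|<r\}\times Y)\le Cr^2$ for small $r$. Second, $z_0$ is a Lebesgue point of $z\mapsto\mu_z(\chi)$ for every continuous $\chi$. Suppose that $\mu_{z_0}\{a\}=\alpha>0$. Let $\chi_s\ge0$ be a standard bump function on $Y$ at scale $s$, with $\chi_s(a)=1$. Let $\beta_r$ be a standard radial probability density about $z_0$ at scale $r\le s$.

We have $\beta_r-\beta_{r/2}=\Delta\varphi_r$, where $\varphi_r$ is supported in $|z-z_0|<r$, $|\varphi_r|\le C$ and $|\nabla\varphi_r|\le C/r$. From $T(dd^c(\varphi_r\chi_s))=0$ we get
$$\Big|\int(\beta_r-\beta_{r/2})\,\mu_z(\chi_s)\,d\mathcal L\Big|\le C\Big(\frac1{rs}+\frac1{s^2}\Big)r^2\le\frac{C'r}{s}.$$
Summing over $r,r/2,r/4,\dots$ gives $\int\beta_r\,\mu_z(\chi_s)\,d\mathcal L\ge\alpha-2C'r/s$. Take $s=Kr$ with $K$ large and fixed. Then the ball of radius $2Kr$ about $(z_0,a)$ has mass at least $cr^2$ for all small $r$, with $c>0$. Hence $(z_0,a)\in E$. ∎

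### C. The atoms of the slices

For a finite measure $\mu$, let $F_k(\mu)$ be the largest mass carried by a set of at most $k$ points. Here $Y=\mathbb P^{n-1}$.

**Lemma 1.5.** *If $T$ is pluriharmonic on $U\times Y$, then $F_k(\mu_z)$ is a subharmonic function of $z$.*

*Proof.* We may assume that the harmonic function $|\mu_z|$ is positive. Fix a disk $D\Subset U$ with center $z_0$ and radius $r$. For almost every $r$, the measure $\|T\|$ does not charge $bD\times Y$, and almost every point of $bD$ is a Lebesgue point of $z\mapsto\mu_z$. We take such an $r$.

Fix an integer $q$, and let $\sigma_b$ be the mean over $\zeta\in bD$ of the measures $|\mu_\zeta|^{1-q}\mu_\zeta^{\otimes q}$ on $Y^q$. Let $\beta_t$ be a smooth radial probability density supported in the interior of $K_t=\{r-t\le|z-z_0|\le r\}$.

*Step 1. There is a pluriharmonic current $S$ on $D\times Y^q$ whose slices $\sigma_z$ have all their marginals equal to $\mu_z$, and such that*
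$$\int\beta_t\,\sigma_z\,d\mathcal L\to\sigma_b\quad\text{weakly as }t\to0.\tag{1.2}$$

Suppose first that $T$ is smooth and strictly positive. Let $\rho(z,w)$ be the density of $\mu_z$ with respect to the invariant probability measure on $Y$. Then $2\pi\,T(dd^cf)=\int(\Box f)\rho$, where $\Box=4\sum\tau^{a\bar b}\partial_a\bar\partial_b$ and $\tau$ is a positive definite Hermitian form on $(1,0)$-covectors with $\tau(dz)=1$. Completing the square, we can write
$$\tau(\alpha\,dz+\eta)=|\alpha+\eta(v_{z,w})|^2+R_{z,w}(\eta).$$
Here $\eta$ is a covector of $Y$, $v$ is a vector field tangent to $Y$, and $R$ is positive definite. On $\bar D\times Y^q$ define
$$\tau_q\Big(\alpha\,dz+\sum\eta_i\Big)=\Big|\alpha+\sum\eta_i(v_{z,w_i})\Big|^2+\sum R_{z,w_i}(\eta_i).$$
The corresponding operator $\Box_q$ is real and elliptic, has no term of order zero, and agrees with $\Box$ on functions of $(z,w_i)$.

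By the maximum principle and the Fredholm alternative, the Dirichlet problem is uniquely solvable for $\Box_q$ and for its adjoint. Let $\rho_q$ solve $\Box_q^*\rho_q=0$ with boundary values $|\mu_\zeta|^{1-q}\prod\rho(\zeta,w_i)$. For $f$ vanishing on the boundary, Green's formula reads
$$\int_{D\times Y^q}(\Box_qf)\rho_q=\int_{bD\times Y^q}\frac{\partial f}{\partial r}\,\rho_q.\tag{1.3}$$
If $\Box_qf\ge0$, then $f\le0$ and the right side is nonnegative. Since $\Box_qf$ can be prescribed arbitrarily, $\rho_q\ge0$. Taking $f$ to depend on $(z,w_i)$ only, and comparing with the case $q=1$, we see that each marginal of $\rho_q$ is $\rho$.

Thus $\rho_q\tau_q$ defines a pluriharmonic current $S$ whose $q$ projections to $D\times Y$ all equal $T$. In particular
$$\|S\|(B\times Y^q)\le q\|T\|(B\times Y)\qquad\text{for }B\subset D.$$
Let $\Delta\varphi_t=\beta_t$, with $\varphi_t=0$ on $bD$. Then $|\varphi_t|\le Ct$, and $\nabla\varphi_t$ is bounded and supported in $K_t$. Putting $f=\varphi_t(z)\psi(w_1,\dots,w_q)$ in (1.3) gives
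$$\Big|\int\beta_t\,\sigma_z(\psi)\,d\mathcal L-\sigma_b(\psi)\Big|\le C_{\psi,q}\big(\|T\|(K_t\times Y)+t\,\|T\|(\bar D\times Y)\big).\tag{1.4}$$

For general $T$, convolve over the transitive group $\mathbb C\times U(n)$ and add a small multiple of the appropriate power of a Kähler form. This gives smooth strictly positive pluriharmonic approximations, whose slices converge to $\mu_\zeta$ for almost every $\zeta\in bD$. The associated currents $S$ have bounded mass. A weak limit has the required marginals and satisfies (1.4), hence (1.2).

*Step 2.* Let $Z\subset Y^q$ be analytic. By (P2), $\sigma_z(Z)=\pi_*(1_{D\times Z}S)$ is subharmonic. Since $Z$ is closed, (1.2) gives
$$\int\beta\,\sigma_z(Z)\,d\mathcal L\le\limsup_{t\to0}\int\beta_t\,\sigma_z(Z)\,d\mathcal L\le\sigma_b(Z)\tag{1.5}$$
for every radial probability density $\beta$ with compact support in $D$.

Put $e(w_1,\dots,w_q)=F_k(q^{-1}\sum\delta_{w_i})$. Each set $\{e\ge j/q\}$ is a finite union of diagonals, hence analytic. Summing (1.5) over $j$ gives
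$$\int\beta\,\sigma_z(e)\,d\mathcal L\le\sigma_b(e).$$
On the left, $\sigma_z(e)\ge F_k(\mu_z)$, because the marginals of $\sigma_z$ are $\mu_z$.

On the right, consider $q$ independent samples from a probability measure $\mu$. The variances of the empirical masses at the atoms of $\mu$ sum to at most $1/q$. Almost surely no other point is repeated. Therefore $\int e\,d\mu^{\otimes q}\le F_k(\mu)+2k/\sqrt q$.

Letting $q\to\infty$, we find that $\int\beta F_k(\mu_z)\,d\mathcal L$ is at most the mean of $F_k(\mu_\zeta)$ over $bD$. At each Lebesgue point $z_0$ of $F_k(\mu_z)$, this yields the sub-mean value inequality on almost every circle. That proves the lemma. ∎

Call $\Psi\in C^2[0,\infty)$ *admissible* if it is concave and nondecreasing and $\Psi(0)=0$. Put
$$T_\Psi=\frac{\Psi(\nu)}{\nu}\,T,$$
where the quotient means $\Psi'(0)$ when $\nu=0$.

**Lemma 1.6.** *If $T$ is pluriharmonic on $U\times Y$ and $\Psi$ is admissible, then $\pi_*T_\Psi$ is superharmonic.*

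*Proof.* By Lemma 1.4 and Taylor's formula,
$$\pi_*T_\Psi=\Psi'(0)|\mu_z|+\int_0^\infty\Psi''(c)\sum_w\big(\mu_z\{w\}-c\big)_+\,dc .$$
The sum equals $\sup_{k\ge0}(F_k(\mu_z)-kc)$, which is subharmonic by Lemma 1.5. Finally, $\Psi''\le0$. ∎

## 2. Proof of Theorem 1

Let $T$ be given by Lemma 1.3. It is pluriharmonic off $\Gamma$. We write $\nu$ for its Lelong number there, and $E=\{\nu>0\}$.

By complexifying parametrizations, we embed $\Gamma$ in a disjoint union $\Sigma$ of complex annuli. The embedding extends past the edges. Choose a harmonic coordinate $y$ so that $\Sigma=\{|y|<a\}$ and $\Gamma$ is the oriented boundary of $\{y>0\}$ along $\{y=0\}$. Put $\Sigma^-=\{y<0\}$, and let $m$ equal $m_j$ on the $j$th annulus. We call the components of $\Sigma\setminus\Gamma$ the *sides*.

By (1.1), $T+m[\Sigma^-]$ is pluriharmonic near $\Gamma$. Hence $\nu$ is bounded and $T$ has no mass on $\Gamma$. By (P2) and Lemma 1.4, $1_\Sigma T=h[\Sigma]$, where $h=\nu$ almost everywhere. The function $h$ is subharmonic on each side, and $\tilde h=h+m1_{\Sigma^-}$ is subharmonic on $\Sigma$.

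Let $\pi:\mathbb P^n\setminus L\to\mathbb P^1$ be a linear projection, where $L$ has codimension $2$. Call $\pi$ *generic* if $L$ misses $\bar\Sigma$, $\pi$ is nonconstant on each annulus, and
$$\int\operatorname{dist}(x,L)^{-2}\,d\|T\|<\infty .$$
By Fubini's theorem almost every $\pi$ is generic.

The blow-up of $\mathbb P^n$ along $L$ is locally a product $U\times\mathbb P^{n-1}$ over $\mathbb P^1$. A smooth function on it has $k$th derivatives $O(\operatorname{dist}(\cdot,L)^{-k})$ on $\mathbb P^n\setminus L$. Cutting off near $L$, we see that the extension of $T$ by zero to the blow-up has finite mass and still satisfies (1.1). In particular $\pi_*T$ differs by a constant from a winding number function of $\pi(\Gamma)$, and so it is bounded.

We shall use the chain rule
$$dd^c\Psi(g)=\Psi'(g)\,dd^cg+\Psi''(g)\,dg\wedge d^cg,$$
valid for bounded subharmonic functions $g\ge0$. Such functions belong to $W^{1,2}_{\rm loc}$.

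**Lemma 2.1.** *Let $\pi$ be generic, $\Psi$ admissible, and $K\subset\Sigma\setminus\Gamma$ compact. Let $\theta:\Sigma\to[0,1]$ be Lipschitz, of compact support, and equal to $1$ near $\Gamma$. Then $H=\pi_*(T_\Psi-\theta\Psi(h)[\Sigma])$ satisfies on $\mathbb P^1$*
$$dd^cH\le\pi_*\Big(1_K(1-\theta)\Psi''(h)\,dh\wedge d^ch-d\theta\wedge d^c\Psi(h)-d\big(\Psi(h)\,d^c\theta\big)\Big).\tag{2.1}$$

*Proof.* By approximation, uniformly and in $W^{1,2}$, we may take $\theta$ smooth. Then $H$ is bounded and the right side of (2.1) is integrable. Using logarithmic cutoff functions, we see that it suffices to prove (2.1) off a finite set.

Every point outside a finite set has a disk neighborhood $U$ with the following properties. The part of $K\cup\operatorname{supp}\theta$ over $U$ lies in disjoint pieces $\Sigma_1,\dots,\Sigma_s$ of $\Sigma$, each mapped biholomorphically onto $U$. Moreover, $\theta\equiv1$ on those pieces that meet $\Gamma$.

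Let $h_i$ be $\tilde h$ if $\Sigma_i$ meets $\Gamma$, and $h$ otherwise, regarded as a subharmonic function on $U$. Let $T^0$ and $T^0_\Psi$ be the restrictions of $T$ and $T_\Psi$ to $\pi^{-1}(U)\setminus\bigcup\Sigma_i$, and put $G=\pi_*T^0_\Psi$. Then
$$H=G+\sum(1-\theta)\Psi(h_i).\tag{2.2}$$

If the $g_i$ are nonnegative harmonic functions on a subdisk of $U$, then $T^0+\sum(h_i+g_i)[\Sigma_i]$ is pluriharmonic over that subdisk. By Lemma 1.6, $G+\sum\Psi(h_i+g_i)$ is superharmonic. That is,
$$dd^cG+\sum\Psi'(h_i+g_i)\,dd^ch_i+\sum\Psi''(h_i+g_i)\,d(h_i+g_i)\wedge d^c(h_i+g_i)\le0.\tag{2.3}$$
We claim that
$$\lambda:=dd^cG+\sum\Psi'(h_i)\,dd^ch_i\le0.\tag{2.4}$$

Taking $g_i=0$ shows that $\lambda$ is a measure with nonpositive singular part. To treat its density, take $g_i(z)=c+\operatorname{Re}(\xi_i(z-z_1))$ with $c>0$, $\xi_i$ and $z_1$ rational, on a disk about $z_1$ where these functions are positive. At almost every point $z$, the densities satisfy (2.3) for all of these countably many choices whose disks contain $z$. We can make the choices so that $g_i(z)\to0$ and $\nabla g_i\to-\nabla h_i(z)$. The last sum in (2.3) then tends to $0$ at $z$. This proves (2.4).

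Now apply $dd^c$ to (2.2). Since $(1-\theta)\Psi'(h_i)\,dd^ch_i\le\Psi'(h_i)\,dd^ch_i$ and $\Psi''\le0$, inequality (2.4) gives (2.1). ∎

Call a side *empty* if $h=0$ almost everywhere on it, and *occupied* otherwise.

**Lemma 2.2.** *There is a $c>0$ such that, on each occupied side, $h\ge c$ almost everywhere on the circles $\{y=t\}$ for a set of $t$ of positive measure.*

*Proof.* Integrating (2.1) over $\mathbb P^1$ gives, in conformal coordinates,
$$\int_K(1-\theta)\,|\Psi''(h)|\,|\nabla h|^2\le-\int\nabla\theta\cdot\nabla\Psi(h).$$
In an occupied side, choose a closed subannulus $B$ on which $h$ is not almost everywhere zero. Take $\theta=1-\eta^2$, where $\eta$ is smooth, vanishes near $\Gamma$, and equals $1$ on $B$ and near the edges of $\Sigma$. Take $K\supset B\cup\operatorname{supp}\nabla\eta$ and $\Psi(t)=\log(1+t/\delta)$. The Schwarz inequality gives
$$\int_B|\nabla\log(h+\delta)|^2\le4\int|\nabla\eta|^2$$
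for all $\delta>0$. Let $\delta\to0$. By Poincaré's inequality, $\log h\in W^{1,2}(B)$. So $\log h$ is essentially bounded on almost every circle of $B$, and the lemma follows. ∎

Let $\Sigma^*$ be the union of the occupied sides. Choose $\theta$ as in Lemma 2.1, depending only on $y$ on each annulus. We arrange that, on $\Sigma^*$, its derivative vanishes almost everywhere off the circles of Lemma 2.2. Let $f$ be a smooth nondecreasing function equal to $0$ on $[0,c/2]$ and to $1$ on $[c,\infty)$.

**Lemma 2.3.** *The positive current*
$$W=f(\nu)[E]+\theta\,(1-f(h))[\Sigma^*]$$
*is pluriharmonic on $\mathbb P^n\setminus\Gamma$.*

*Proof.* Let $\Psi$ be admissible and equal to a constant $\kappa$ on $[c,\infty)$. At almost every point of $\Sigma^*$ where $\nabla\theta\ne0$, we have $\Psi(h)=\kappa$ and $\nabla\Psi(h)=0$. On the empty sides $\Psi(h)=0$. So (2.1), with $K=\emptyset$, becomes
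$$dd^cH\le-\kappa\,\pi_*\,d(1_{\Sigma^*}d^c\theta).$$
Both sides annihilate the constant function on $\mathbb P^1$. Hence they are equal.

Write $f=\Psi_1-\Psi_2$, where both functions are admissible and constant on $[c,\infty)$. This is possible because $f''$ is supported in $[c/2,c]$. Then
$$W=T_{\Psi_1}-T_{\Psi_2}-\theta f(h)[\Sigma]+\theta[\Sigma^*].$$
Let $\Gamma^*$ be the part of $b[\Sigma^*]$ lying on $\Gamma$, and put
$$\Theta(u)=W(dd^cu)-\Gamma^*(d^cu).$$
Subtract the two equalities just obtained and apply Stokes' theorem on $\Sigma^*$. We get $\Theta(g\circ\pi)=0$ for every generic $\pi$ and every $g\in C^\infty(\mathbb P^1)$.

It remains to deduce that $\Theta=0$. Let $\pi_0(x)=x_1/x_0$. The second derivatives of $g\circ\pi_0$ are $O(\operatorname{dist}(\cdot,L)^{-2})$ and hence integrable. By Fubini's theorem, $\Theta$ annihilates the smooth functions
$$\int_{U(n+1)}(g\circ\pi_0\circ\gamma)\,\phi(\gamma)\,d\gamma,\qquad\phi\in C^\infty(U(n+1)).\tag{2.5}$$
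The spaces $\mathcal S_j$ of spherical harmonics of bidegree $(j,j)$ are irreducible under $U(n+1)$, and they span a dense subspace of $C^\infty(\mathbb P^n)$. If $g(z)=\operatorname{Re}(z^j)/(1+|z|^2)^j$, then $g\circ\pi_0$ has positive inner product with $\operatorname{Re}(x_1^j\bar x_0^j)/|x|^{2j}\in\mathcal S_j$. By Schur orthogonality the functions (2.5) include all of $\mathcal S_j$. So $\Theta=0$. ∎

*Completion of the proof.* The support $X_0$ of $W$ in $\mathbb P^n\setminus\Gamma$ lies in $\{\nu\ge c/2\}\cup\bar\Sigma$. This set is closed there, and it has finite area by Lemma 1.4. By (P3), $X_0$ is an analytic curve. Since $W\ge\theta[\Sigma^*]$, it contains every occupied side.

By Bishop's theorem [Bi], an analytic curve of finite area in the complement of an analytic set has analytic closure. Applying this to $X_0\setminus\Sigma$, we see that $X=X_0\cup\Sigma$ is analytic near $\Gamma$.

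Shrink $\Sigma$ so that $X_0$ misses the outer edge of each side not contained in $X_0$. Let $R$ be the normalization of $X$. Outside a compact set, $R$ consists of finitely many annular ends, all lying in empty sides.

By (P2), $1_XT$ is given by a bounded function $h\ge0$ on $R$. This function is subharmonic off $\Gamma$, and $h+m1_{\Sigma^-}$ is subharmonic near $\Gamma$. Here we use that isolated singularities of bounded subharmonic functions are removable. Thus
$$u\longmapsto\int_Rh\,dd^cu-\Gamma(d^cu)$$
is a positive measure on $R$. It has compact support, since $h=0$ on the ends, and it annihilates $u=1$. So it is zero.

It follows that $h$ is harmonic off $\Gamma$, and that $\partial h$ extends across $\Gamma$ to a holomorphic $1$-form on $R$. This form vanishes on the ends. Hence it vanishes identically on each noncompact component of $R$. On such a component, $h$ is locally constant off $\Gamma$, is zero on an end, and jumps by $m_j$ across $\Gamma_j$. So its values are nonnegative integers.

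Let $R'$ be the union of the components of $R$ whose images lie in no algebraic curve. By Chow's theorem they are noncompact. They contain exactly the nonalgebraic components of $\Gamma$. The image $V$ of $h[R']$ is therefore a positive holomorphic chain with $bV=\Gamma'$. Since $V\le T$, we have $\operatorname{vol}V\le\Lambda$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

Recall that $M$ is *maximally complex* if each of its tangent spaces contains a complex subspace of dimension $p-1$. A real analytic maximally complex manifold is a real hypersurface in a complex submanifold of dimension $p$, which we call its *collar*.

**Lemma 3.1.** *An algebraic component $M_j$, with either orientation, satisfies the linking condition with some constant.*

*Proof.* The manifold $M_j$ is maximally complex on a dense set, hence everywhere. Its collar is a smooth local branch of an irreducible algebraic variety of dimension $p$. So $M_j$ lifts to a closed real hypersurface in a projective desingularization $\tilde X$ of that variety.

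By Hodge theory, $[M_j]=\alpha+b(h[\tilde X])$, where $\alpha$ is a harmonic $1$-form. The function $h$ is smooth apart from a jump across $M_j$, so it is bounded and we may take $h\ge0$. Since $\tilde X$ is Kähler, $d^c\alpha=0$. The image $T$ of $h[\tilde X]$ in $\mathbb P^n$ therefore satisfies $T(dd^c\beta)=M_j(d^c\beta)$ for all smooth $(p-1,p-1)$-forms $\beta$.

Given $A$, average $[A]$ over automorphisms near the identity. This gives a smooth positive form $\deg A\cdot\omega^p+dd^c\beta$ vanishing near $M_j$. Then
$$\operatorname{link}(M_j,A)=M_j(d^c\beta)=T(dd^c\beta)\ge-T(\omega^p)\deg A.\qquad∎$$

Part (b) of the theorem follows by addition.

*Remark.* Let $\Gamma$ be the oval of $w^2=z^3-z$ over $[-1,0]$, and suppose that $\Gamma=bV$ for a holomorphic chain $V$. The complement of $\Gamma$ in the projective cubic is connected, so $V$ has constant multiplicity along it. But $V+[\Sigma^-]$ is closed near $\Gamma$. By [HS] it has equal multiplicities on the two sides of $\Gamma$. This contradiction shows that $\Gamma$ does not bound.

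**Lemma 3.2.** *A real analytic cycle satisfying the linking condition is maximally complex.*

*Proof.* For $p=1$ there is nothing to prove. Let $p=2$, and suppose that $M$ is totally real at some point. Choose local holomorphic coordinates $(s+it,w)$, with $s,t\in\mathbb R^3$, in which $M=\{t=0,\ w=0\}$. Let $\psi(t,w)$ be a bump function equal to $1$ near $0$, and let $\sigma=\pm1$. Put
$$v_k=(t_1\cos ks_3+\sigma t_2\sin ks_3)\,\psi(kt,kw)+C\big(k^{-2}+|t|^2+|w|^2\big)^{1/2}.$$
The last term is strictly plurisubharmonic. Rescaling by $k$ shows that, for a large $C$ independent of $k$, the $v_k$ are plurisubharmonic and uniformly bounded in $C^1$. So for a fixed cutoff function $\chi$, multiplied by a small constant, $u_k=\chi v_k$ satisfies $\omega+dd^cu_k\ge0$ on $\mathbb P^n$.

On $M$ we have $d^cu_k=\pm(2\pi)^{-1}\chi\gamma_k+O(1/k)$ in $C^1$, where
$$\gamma_k=\cos ks_3\,ds_1+\sigma\sin ks_3\,ds_2,\qquad\gamma_k\wedge d\gamma_k=-\sigma k\,ds_1\wedge ds_2\wedge ds_3 .$$
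The integral in Lemma 1.1 is therefore
$$\int_Md^cu_k\wedge(2\omega+dd^cu_k)=-\frac{\sigma k}{4\pi^2}\int_M\chi^2\,ds_1\wedge ds_2\wedge ds_3+O(1).$$
For one choice of $\sigma$ this tends to $-\infty$, a contradiction.

For $p>2$ we use induction, as in [AW, §5]. Suppose that the maximal complex subspace of $T_xM$ has dimension $r\le p-2$. If $r\ge1$, choose a hyperplane through $x$ not containing this subspace. If $r=0$, choose any hyperplane through $x$ that is transversal to $M$ at $x$. In either case the section is smooth and not maximally complex at $x$. Nearby hyperplanes have the same property at nearby points, and by Sard's theorem one of them is transversal to all of $M$. This contradicts Lemma 1.2 and the induction hypothesis. ∎

**Lemma 3.3.** *Let $B$ be a connected complex submanifold of dimension $p$, not necessarily closed, that lies in no $p$-dimensional algebraic variety. For almost every linear subspace $L$ of codimension $p-1$, no open piece of the curve $B\cap L$ lies in an algebraic curve.*

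*Proof.* The pairs $(x,L)$ such that $L$ meets $B$ transversally at $x$ form a connected complex manifold $I$. Let $I_d$ be the set of pairs such that, for every $e$, the homogeneous polynomials of degree $e$ restrict to a space of dimension at most $de+1$ on the germ of $B\cap L$ at $x$. This is an analytic subset of $I$, defined by the vanishing of minors of matrices of jets. It contains each pair whose germ lies in an algebraic curve of degree at most $d$. If every $I_d$ is a proper subset, the lemma follows from the theorems of Sard and Fubini.

Suppose instead that $I_d=I$. Write a piece of $B$ as a graph $w=\phi(z)$ over a polydisk in $\mathbb C^p$. On each line parallel to the $z_i$-axis, the monomials of degree at most $2d$ in $z_i$ and $\phi_l$ are linearly dependent, since there are more than $2d^2+1$ of them. So each $\phi_l$ is algebraic in each variable separately. A holomorphic function with this property is algebraic [BM, Ch. IX]. This contradicts the hypothesis on $B$. ∎

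*Proof of Theorem 2(a).* We may assume $p\ge2$. By Lemma 3.2, $M$ is maximally complex. Let $L$ denote a linear subspace of codimension $p-1$. Lemma 3.3, applied to the collars, shows that for almost every $L$ the nonalgebraic part of $M\cap L$ is $M'\cap L$. By Lemma 1.2 and Theorem 1,
$$M'\cap L=bV_L,\qquad V_L\ge0,\qquad\operatorname{vol}V_L\le\Lambda_L,\tag{3.1}$$
where $V_L$ has no component in an algebraic curve.

We first show that $M'$ bounds some holomorphic chain. For this step the value of $\Lambda$ is irrelevant. By Lemma 3.1 we may therefore assume $M=M'$. We may also assume that all the multiplicities are $1$. Indeed, replace $m_j[M_j]$ by $m_j$ disjoint real analytic parallel copies on the outer side of $M_j$ in its collar. This changes $M$ by the boundary of a positive chain, so it preserves the linking condition. By [HS] it does not affect whether $M$ bounds a holomorphic chain.

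Since $\Lambda_L$ is locally bounded, we can pass to limits of positive chains in (3.1). It follows that every transversal section $M\cap L$ bounds a holomorphic $1$-chain. We now apply the theorem of Dolbeault and Henkin [DH]: a compact oriented maximally complex smooth $(2p-1)$-manifold in $\mathbb P^n$ bounds a holomorphic $p$-chain if its transversal sections by linear subspaces of codimension $p-1$ bound holomorphic $1$-chains.

Return to the original $M$, and write $M'=bV$ with $V=\sum n_i[V_i]$. By the constancy theorem, $b[V_i]$ is a combination of components of $M'$ contained in $\overline{V_i}$. So those $V_i$ that lie in $p$-dimensional algebraic varieties have no boundary, and we discard them.

For almost every $L$, the current $V\cap L-V_L$ is closed. By [HS] and Chow's theorem it is an algebraic $1$-cycle. But neither $V\cap L$ nor $V_L$ has a component in an algebraic curve, by Lemma 3.3 and (3.1). Hence $V\cap L=V_L$.

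Each $V_i$ meets a set of subspaces $L$ of positive measure. For almost every $L$, the curves $V_i\cap L$ are reduced and have no common components. So all the $n_i$ are positive. Finally, by Crofton's formula and Lemma 1.2,
$$\operatorname{vol}V=\int\operatorname{vol}V_L\,dL\le\int\Lambda_L\,dL=\Lambda.\qquad∎$$

*Proof of the Corollary.* Choose $N\subset\mathbb C^n$, so that $\ell(M,A)=\#(N,A)$. Suppose that the infimum is a finite number $-\lambda$. Distant linear spaces show that $\lambda\ge0$. Varieties at infinity do not meet $N$, so the linking condition holds with $\Lambda=\lambda+\int_N\omega^p$.

Let $V$ be the chain given by Theorem 2. The degree $\delta$ of the closed current $V-N$ is an integer, and $\delta\le\lambda$. Also
$$0\le\#(V,A)=\ell(M,A)+\delta\deg A$$
for every $A$, so $\lambda\le\delta$. Thus $\lambda=\delta$. This integer is the degree of the intersection of $V$ with the hyperplane at infinity. If $\lambda<1$, that intersection is empty. ∎

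## 4. Proof of Theorem 3

Let $P(z,w)$ be a polynomial of degree $d\ge1$, and put $u=d^{-1}\log|P|$. For a continuous function $g$ on the unit circle and $a>0$, let
$$I(g,a)=\operatorname*{mean}_{|z|=|\zeta|=1}u\big(z,g(z)+a\zeta\big).$$
For fixed $z$, the mean of $u(z,w+a\zeta)$ over $\zeta$ is a constant plus $d^{-1}\sum\log\max(|w-w_i|,a)$, where the $w_i$ are the roots of $P(z,\cdot)$. Hence
$$|I(g,a)-I(g',a)|\le a^{-1}\sup|g-g'|.\tag{4.1}$$

**Lemma 4.1.** *Let $g$ be a Laurent polynomial with exponents in $[-D,D]$, where $D\ge1$. Let $q\ge2$ be an integer and $0<a'\le a$. Then, with an absolute constant $C$,*
$$I(g+az^q,a')\ge I(g,a)-C\,\frac Dq\log\frac{qa}{a'} .$$

*Proof.* Put $\delta=a'/(qa)$. By (4.1), the left side is at least the mean over $|s|\le\delta$ of $I(g+ae^{is}z^q,a')$, minus $1/q$. Substituting $\xi=e^{is}z^q$, we have
$$I(g+ae^{is}z^q,a')=\operatorname*{mean}_{|\xi|=|\zeta|=1}\ \frac1q\sum_{z^q=\xi e^{-is}}u\big(z,g(z)+a\xi+a'\zeta\big).$$
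For almost all $\xi$ and $\zeta$, the function $P(z,g(z)+a\xi+a'\zeta)$ is a nonzero Laurent polynomial with at most $2Dd$ zeros $\alpha\ne0$. For each of these zeros,
$$\operatorname*{mean}_{|s|\le\delta}\ \frac1q\sum_{z^q=\xi e^{-is}}\log|z-\alpha|
=\frac1q\operatorname*{mean}_{|s|\le\delta}\log|\alpha^q-\xi e^{-is}|
\ge\log^+|\alpha|-\frac Cq\log\frac1\delta .$$
Now $\log^+|\alpha|$ is the mean of $\log|z-\alpha|$ on the unit circle. So, at a cost of $2C(D/q)\log(1/\delta)$, we may replace the finite sum by the mean over $|z|=1$. The resulting triple mean is at least $I(g,a)$, by subharmonicity in $\zeta$. ∎

Fix $0<\rho<1$. Put
$$q_j=2^{3^j},\qquad a_j=q_j^{1-j},\qquad b_j=\rho^ja_{j+1}/q_j,\qquad f(z)=\sum_{j\ge1}\big(a_jz^{q_j}+b_jz^{-j}\big).$$
The function $f$ is holomorphic for $0<|z|<1$ and $C^\infty$ up to the unit circle. It satisfies $|f|\le3$ for $\rho\le|z|\le1$. It has an essential singularity at $0$. By Hadamard's gap theorem it continues across no point of the unit circle.

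Let $\Gamma$ be the graph of $f$ over the unit circle. It lies on no algebraic curve, since otherwise $f$ would be algebraic.

Suppose that $P$ has no zero on $\Gamma$. Let $f_j$ be the $j$th partial sum of $f$, with $f_0=0$. Lemma 4.1, with $D=q_{j-1}$, and (4.1) give
$$I(f_j,a_{j+1})\ge I(f_{j-1},a_j)-C(3j+1)\,q_j^{-2/3}\log q_j-q_j^{-1}.$$
The errors are summable and do not depend on $P$ or $\rho$. Let $J(r)$ be the mean of $u(z,f(z))$ over $|z|=r$. Since $a_1=1$ and $u$ is continuous near $\Gamma$, we obtain
$$J(1)\ge I(0,1)-C_1$$
with an absolute constant $C_1$.

By Mahler's inequality, the sum of the moduli of the coefficients of $P$ is at most $4^de^{dI(0,1)}$. Hence $J(\rho)\le I(0,1)+\log12$.

Now let $P$ be a reduced equation for the curve $A$. The function $d\cdot J(r)$ is convex in $\log r$. Its slope at $r=1$ is the winding number of $P$ on $\Gamma$, which equals $\ell(\Gamma,A)$ by [AW, Lemma 1.2]. Therefore
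$$\ell(\Gamma,A)\ge d\,\frac{J(1)-J(\rho)}{\log(1/\rho)}\ge-\frac{C_1+\log12}{\log(1/\rho)}\,\deg A .$$
For small $\rho$ this is the required inequality.

Suppose that $\Gamma=bV$ for a holomorphic chain $V$ in $\mathbb P^2$. Let $G$ be the graph of $f$ over $0<|z|<1$. By Picard's theorem almost every line meets $G$ infinitely often, so $G$ has infinite area. Since $G$ is connected and $V$ has finite mass, $V$ has multiplicity zero along $G$.

Near $\Gamma$ the current $V-[G]$ is closed, so by [HS] it is a holomorphic chain there. Its support is an analytic curve containing $G$ near $\Gamma$. Away from a discrete set, the relevant branch of this curve is a graph over the $z$-axis. So $f$ continues across some point of the unit circle, a contradiction.

For general $p$, take $M=\Gamma\times\mathbb P^{p-1}$ in the Segre embedding of $\mathbb P^2\times\mathbb P^{p-1}$. This manifold is not algebraic, because $\Gamma$ is not. A variety $A$ of codimension $p$ in general position meets the Segre variety in a curve. The projection of that curve to $\mathbb P^2$ is a positive cycle $A'$ of degree at most a constant times $\deg A$. If $N\subset\mathbb C^2$ and $bN=\Gamma$, then
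$$\#(N\times\mathbb P^{p-1},A)=\#(N,A')\ge-\varepsilon\deg A' .$$
So $M$ satisfies the linking condition. The preceding argument, applied to $G\times\mathbb P^{p-1}$, shows that $M$ bounds no holomorphic chain. This proves Theorem 3. ∎
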